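# Helicity modulus in the multilayer XY model by correlation inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Nelson–Kosterlitz criterion is routinely applied to coupled XY layers, although for more than one layer it has rested on renormalization-group arguments and simulations. We prove that, for any finite number of ferromagnetically coupled layers, the total helicity modulus defined by twisting a clamped boundary is either zero or at least $2T/\pi$. It jumps at the temperature where all charged correlation functions change from exponential to algebraic decay. The temperatures at which finite samples cross the line $2T/\pi$ are upper bounds on this critical temperature and converge to it. We then apply the result to the bilayer, which has no BKT-paired phase and whose single-slab helicity modulus never vanishes.

## I. Introduction

The two-dimensional XY model has no spontaneous magnetization, yet at low temperature it resists a twist of its boundary. This rigidity is measured by the helicity modulus $\Upsilon$ [1], and it is lost at the Berezinskii–Kosterlitz–Thouless (BKT) transition [2,3]. Nelson and Kosterlitz predicted that $\Upsilon$ cannot take values between $0$ and $2T/\pi$, and that it equals $2T/\pi$ at the transition [4].

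For a single layer much of this picture has been proved. Correlations are bounded above by a power law [5], and at low temperature also from below [6]. Chayes showed that the stiffness is discontinuous [7]. The dual height function has led to a dichotomy between exponential and algebraic decay and to a universal gap in the height variance [8,9]. Most recently, a preprint by OpenAI [10] showed that a height coefficient, equal to $4\pi^2\Upsilon/T$ in our notation, is either zero or at least $8\pi$, with equality at the critical point. That proof uses planar duality, which is lost when two layers are coupled.

The phase diagram of the bilayer has been disputed. Bighin *et al.* [11] proposed an intermediate BKT-paired phase, in which in-layer correlations decay exponentially while those of inter-layer pairs decay algebraically. Masini *et al.* [12] computed a total and a single-slab helicity modulus by the worm algorithm, and interpreted their two crossings with $2T/\pi$ as the boundaries of this phase. They assumed the single-layer value for the jump of the total modulus, and left its justification open, along with the case of more layers. Xiao, Deng and Dong [13] then found a single transition by simulations and spin-wave arguments. Ponticelli *et al.* [14] reached the same conclusion, with data consistent with a universal jump under a common twist.

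Here we prove the Nelson–Kosterlitz bound, with the constant $2/\pi$, for any number of layers and arbitrary layer-dependent ferromagnetic couplings. We also prove that the jump occurs exactly where the correlations change their decay. The strategy is to make the energy–entropy argument of Ref. [3] exact. The single-layer proof of Ref. [10] is the closest earlier work, and it also combines subadditivity, a Gaussian-type inequality and a sum over vortex sectors. Our argument works directly with the spins and needs no height function. We do not prove that the bound is an equality at the critical point.

Section II defines the model and its helicity modulus. Section III derives the inequalities we need. Section IV states and proves the main theorem and applies it to the bilayer, and Section V contains our conclusions.

## II. The multilayer model

We consider angles $\theta_{i,m}$, with $i\in\mathbb Z^2$ and $m=1,\dots,M$, and the Hamiltonian

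$$
H=-\sum_{m}J_m\sum_{\langle ij\rangle}\cos(\theta_{i,m}-\theta_{j,m})-\sum_{m<m'}K_{mm'}\sum_i\cos(\theta_{i,m}-\theta_{i,m'}).\tag{1}
$$

Here $J_m>0$, $K_{mm'}\ge0$, and the nonzero $K_{mm'}$ connect all the layers. The model of Ref. [12] has $J_m=J$ and a coupling $K$ between adjacent layers. We set $\beta=1/T$ and $\mathcal J=\sum_mJ_m$. Infinite-volume averages are limits of free boxes. By Ginibre's inequality [15] these limits exist and have the symmetries of the square lattice.

Let $p$ be an integer-valued function on the spins with finite support, and call $q=\sum p_{i,m}$ its *charge*. The associated correlation function is

$$
G_p(r)=\Big\langle\cos\sum_{i,m}p_{i,m}(\theta_{i,m}-\theta_{i+r,m})\Big\rangle .\tag{2}
$$

The in-layer function $G(r)=\langle\cos(\theta_{0,1}-\theta_{r,1})\rangle$ has $q=1$. The pair function of Refs. [11,12], built from $\theta_{0,1}+\theta_{0,2}$, has $q=2$.

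To define the helicity modulus we use a *cell* of side $\ell$, made of all the spins above $\{0,\dots,\ell\}^2$. In-layer bonds along its boundary have half the usual coupling, so that cells tile the lattice exactly. The $M$ spins above each boundary site are clamped to a common angle, which varies linearly along each side.

Let $a=(a_1,a_2,a_3,a_4)$ be the total increments of this angle along the bottom, top, left and right sides, measured rightwards or upwards. The boundary condition is consistent when

$$
a_1+a_4-a_2-a_3\in2\pi\mathbb Z .\tag{3}
$$

We call the integer in Eq. (3) the *vorticity* of $a$. With $Z_\ell(a)$ the partition function and $\mathbf e=(1,1,0,0)$, we define

$$
z_\ell(a)=\frac{Z_\ell(a)}{Z_\ell(0)},\qquad f_\ell(t)=-\ln z_\ell(t\mathbf e),\qquad \kappa_\ell=f_\ell''(0).\tag{4}
$$

The total helicity modulus of the cell is $\Upsilon_\ell=T\kappa_\ell$. We show below that $\kappa_\ell$ has a limit $\kappa$, and we put $\Upsilon=T\kappa$.

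In the path representation of Ref. [12], $\kappa_\ell=\langle(\sum_m\mathcal W_m)^2\rangle$, where $\ell\mathcal W_m$ is the sum of the currents on the $x$-bonds of layer $m$ and paths may end on the boundary. The same expression on an $L\times L$ torus, multiplied by $T$, is the estimator $\Upsilon^\parallel_{\rm tot}(L)$ used there.

## III. Correlation inequalities for multilayer models

We start from a general ferromagnet with phase shifts. Let $\mathbb G$ be a closed subgroup of $(\mathbb R/2\pi\mathbb Z)^N$ with Haar measure $d\theta$. For finitely many $\lambda_\alpha\ge0$ and $k_\alpha\in\mathbb Z^N$, put

$$
Z(A)=\int_{\mathbb G}d\theta\,\exp\sum_\alpha\lambda_\alpha\cos(k_\alpha\cdot\theta+A_\alpha).\tag{5}
$$

Let $z(A)=Z(A)/Z(0)$, and let $g(k)$ be the average of $\cos(k\cdot\theta)$ at $A=0$.

**Lemma 1.** *(a) We have $0<z(A)=z(-A)\le1$ and $0\le g\le1$.*

*(b) Increasing a coupling, adding a term with any shift, or passing to a closed subgroup cannot increase $z(A)$ and cannot decrease $g(k)$.*

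*(c) For all $A,A'$,*

$$
z(A+A')\,z(A-A')\ge z(A)^2z(A')^2,\tag{6}
$$

*and $g$ satisfies the same inequality.*

Parts (a) and (b) are known consequences of Ginibre's method [15,16]; see also Ref. [17]. Part (c) is the analogue for spins of the inequality of Regev and Stephens-Davidowitz for lattice Gaussians [18], which was applied to height functions in Refs. [19,10]. We give a direct proof.

*Proof.* Part (a) follows by expanding each exponential in a Fourier series, whose coefficients $I_n(\lambda_\alpha)$ are nonnegative and even in $n$.

A closed subgroup is the set on which finitely many functions $\cos(k\cdot\theta)$ equal $1$. Adding these terms without shifts and sending their couplings to infinity produces its Haar measure. It therefore suffices to work on the full torus and, in (b), to vary one coupling. For $g$, statement (b) is then Ginibre's inequality.

Take two replicas with shifts $A$ and $A'$, and write their angles as $\theta=u+v$ and $\theta'=u-v$. If $u,v$ are independent and uniform, so are $\theta,\theta'$. With $A^\pm=A\pm A'$, the joint weight is

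$$
\exp\sum_\alpha2\lambda_\alpha\cos\!\big(k_\alpha\!\cdot\! u+\tfrac12A^+_\alpha\big)\cos\!\big(k_\alpha\!\cdot\! v+\tfrac12A^-_\alpha\big)=\sum_n\gamma_n\Phi_n(u,A^+)\Phi_n(v,A^-),\tag{7}
$$

where $\Phi_n(u,A)=\prod_\alpha\cos^{n_\alpha}(k_\alpha\cdot u+A_\alpha/2)$ and $\gamma_n=\prod_\alpha(2\lambda_\alpha)^{n_\alpha}/n_\alpha!\ge0$.

For $A'=0$, the derivative $-\partial\ln z(A)/\partial\lambda_\alpha$ is the two-replica average of

$$
\cos(k_\alpha\cdot\theta')-\cos(k_\alpha\cdot\theta+A_\alpha)=2\sin\!\big(k_\alpha\!\cdot\! u+\tfrac12A_\alpha\big)\sin\!\big(k_\alpha\!\cdot\! v+\tfrac12A_\alpha\big).
$$

By Eq. (7) this average is a sum of squares, which proves (b).

Integrating Eq. (7) gives $Z(A)Z(A')=\sum_n\gamma_n\phi_n(A^+)\phi_n(A^-)$, with $\phi_n=\int\Phi_n\,du$. In particular $\sum_n\gamma_n\phi_n(A)^2=Z(A)Z(0)$. The Cauchy–Schwarz inequality now gives Eq. (6). For $g$, set the shifts to zero and insert $e^{ik\cdot\theta+ik'\cdot\theta'}=e^{i(k+k')\cdot u}e^{i(k-k')\cdot v}$. The resulting integrals are real, and the same argument applies. ∎

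For $F=-\ln z$, Eq. (6) reads

$$
F(A+A')+F(A-A')-2F(A)\le2F(A').\tag{8}
$$

Letting $A'\to0$ shows that the Hessian of $F$ is largest at $A=0$. Hence $F$ is bounded above by its quadratic Taylor approximation at $0$. Passing to the trivial subgroup also gives $F(A)\le\frac12\sum_\alpha\lambda_\alpha A_\alpha^2$.

A clamped boundary fits this setting. We choose any angles $\varphi$ with the prescribed boundary values and substitute $\theta\to\theta+\varphi$, which turns the boundary condition into shifts. Thus $z_\ell$ satisfies Eq. (6).

Let $Q_\ell$ be the Hessian form of $-\ln z_\ell$ at $0$, on the space of data with zero vorticity. On that space

$$
z_\ell(a)\ge e^{-Q_\ell(a)/2},\qquad Q_\ell(a)\le2\beta\mathcal J|a|^2,\qquad Q_\ell(t_1,t_1,t_2,t_2)=\kappa_\ell(t_1^2+t_2^2).\tag{9}
$$

The second bound follows by choosing $\varphi$ bilinear, and the last identity follows from the symmetry of the square. A linear $\varphi$ gives $\kappa_\ell\le\beta\mathcal J$.

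Now tile a cell of side $L=b\ell+j$, where $0\le j<\ell$, with $b^2$ cells of side $\ell$ and with unit cells. Freeze all their boundaries at the linear profile. This is a restriction to a subgroup, so Lemma 1(b) gives

$$
L^2\kappa_L\le b^2\ell^2\kappa_\ell+(L^2-b^2\ell^2)\beta\mathcal J .
$$

Likewise, freezing the two coordinate axes of a torus turns it into a cell. We conclude that

$$
\kappa=\lim_{\ell\to\infty}\kappa_\ell=\inf_\ell\kappa_\ell,\qquad\kappa_{b\ell}\le\kappa_\ell,\qquad\Upsilon^\parallel_{\rm tot}(L)\le\Upsilon_L .\tag{10}
$$

To go beyond subadditivity we must let the cell boundaries fluctuate. Divide a cell of side $b\ell$ into $b^2$ cells $B$ of side $\ell$. A *configuration* $a$ assigns a real increment $a_\sigma$ to every side $\sigma$ of these cells, so that the data $a_B$ of each cell satisfy Eq. (3). For a fixed $\epsilon>0$, define

$$
w(a)=\prod_\sigma e^{-\epsilon\ell^2[1-\cos(a_\sigma/\ell)]},\qquad\Omega(a)=w(a)\prod_Bz_\ell(a_B).\tag{11}
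$$

Both functions are even and have period $2\pi\ell$ in each $a_\sigma$. Both satisfy Eq. (6), since each factor of $w$ is the case $k_\alpha=0$ of Lemma 1. When all $|a_\sigma|\le\pi\ell$,

$$
e^{-\epsilon|a|^2/2}\le w(a)\le e^{-2\epsilon|a|^2/\pi^2},\tag{12}
$$

and the lower bound holds for every $a$. Let $\Gamma$ be the compact group of configurations, taken modulo $2\pi\ell$, that vanish on the outer boundary.

**Lemma 2.** *Let $\bar a$ be a configuration that is constant along each of the four outer sides, with total increments $\hat a$. For every closed subgroup $\Gamma'\subset\Gamma$ and for $\tau=0$ or $1$,*

$$
z_{b\ell}(\hat a)\ge\frac{\int_{\Gamma'}da\;w(a+\tau\bar a)\prod_Bz_\ell(a_B+\bar a_B)}{\int_{\Gamma'}da\;\Omega(a)} .\tag{13}
$$

*Proof.* By linear interpolation, a configuration defines angles on the grid of cell boundaries, equal in all layers. Subtract the angles defined by $\bar a$, so that they appear as shifts. Restrict the remaining grid angles to the closed subgroup defined by $\Gamma'$. For each side add the term $\epsilon\ell^2\cos[(a_\sigma+\tau\bar a_\sigma)/\ell]$. It has the form allowed in Eq. (5), because $a_\sigma/\ell$ is the angle difference across one bond. By Lemma 1(b) these operations cannot increase $z$. Integrating over the interior of every cell gives the right-hand side. ∎

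## IV. Results

**Theorem.** *For the model (1) there is a temperature $T_c\in(0,\pi\mathcal J/2]$ with the following properties.*

*(i) The helicity modulus satisfies*

$$
\Upsilon=0\quad\text{for }T>T_c,\qquad\Upsilon\ge\frac{2T}{\pi}\quad\text{for }T\le T_c .\tag{14}
$$

*(ii) Let $p$ have charge $q\ne0$. For $T>T_c$, $G_p$ decays exponentially. For $T\le T_c$ there is a finite $\gamma$ such that, as $|r|\to\infty$,*

$$
|r|^{-\gamma}\le G_p(r)\le|r|^{-q^2T/(2\pi\Upsilon)+o(1)} .\tag{15}
$$

*(iii) At every temperature, if $q\neq0$,*

$$
G(r)^{q^2+o(1)}\le G_p(r)\le G(r)^{1-o(1)} .\tag{16}
$$

*If $q=0$, then $G_p$ is bounded below by a positive constant.*

*(iv) For every $\ell$, the equation $\Upsilon_\ell(T)=2T/\pi$ has a unique solution $T_\ell^*$. It satisfies $T_c\le T^*_{b\ell}\le T^*_\ell$ for all integers $b\ge1$, and $T^*_\ell\to T_c$.*

Steps 1–3 show that $\kappa$ cannot lie in $(0,2/\pi)$. Steps 4–6 connect $\kappa$ with the correlations. Throughout, $c$ and $C$ are positive constants independent of $\ell$ and $b$.

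### Step 1. Finite twists become harmonic

We claim that for every real $t$,

$$
f_\ell(t)\to\kappa t^2/2\qquad(\ell\to\infty).\tag{17}
$$

Take $b=3$ and label the cell corners by $\{0,\dots,3\}^2$. Let $h$ be the configuration of increments of the function that equals $1$ at $(2,1)$ and $(2,2)$ and vanishes at the other corners. On the central cell, $h_B=\mathbf e$.

Apply Lemma 2 with $\tau=0$, with $\bar a_B=t\mathbf e$ on every cell, and with $\Gamma'=\{sh:-\pi\ell<s\le\pi\ell\}$. Let $\mathbb E$ denote the average over $s$ with the even density proportional to $\Omega(sh)$, and put $F=-\ln z_\ell$. Jensen's inequality and the symmetry $s\to-s$ give

$$
f_{3\ell}(3t)\le\tfrac12\sum_B\mathbb E\big[F(sh_B+t\mathbf e)+F(sh_B-t\mathbf e)-2F(sh_B)\big].
$$

By Eq. (8), each of the eight outer cells contributes at most $f_\ell(t)$. Dividing by $t^2/2$ and letting $t\to0$ yields $9\kappa_{3\ell}\le8\kappa_\ell+\mathbb E f_\ell''(s)$. Hence

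$$
\mathbb E\,[\kappa_\ell-f_\ell''(s)]\le9(\kappa_\ell-\kappa_{3\ell})\to0 .
$$

The integrand is nonnegative, because the Hessian is largest at zero. By Eqs. (9) and (12), the density of $s$ is at least $ce^{-Cs^2}$. Therefore $f_\ell''\to\kappa$ in $L^1$ on bounded intervals. Since $f_\ell(0)=f_\ell'(0)=0$, Eq. (17) follows.

### Step 2. A positive stiffness suppresses vortices

We claim that if $\kappa>0$, then

$$
z_\ell(a)\to0\quad\text{for every fixed }a\text{ of nonzero vorticity}.\tag{18}
$$

Write $\zeta(x,y)=z_\ell(x,y,0,0)$. By symmetry, $\zeta(x,y)=\zeta(y,x)=\zeta(-x,-y)$.

Take $b=2$, $\tau=0$ and $\bar a_B=t\mathbf e$. Let $\Gamma'$ consist of the configurations equal to $2\pi n$ on one chosen interior horizontal side and to zero elsewhere, with $n$ an integer modulo $\ell$. Denote by $w_n$ the corresponding value of $w$. Lemma 2 gives

$$
e^{-f_{2\ell}(2t)}\ge\rho\sum_n\mu_nX_n,\qquad\rho=e^{-2f_\ell(t)},\qquad X_n=\frac{\zeta(t,t+2\pi n)^2}{\zeta(0,2\pi n)^2}.
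$$

Here $\mu_n=\mu_{-n}$ is the probability distribution proportional to $w_n\zeta(0,2\pi n)^2$.

Equation (6) gives $X_nX_{-n}\ge\rho^2$, so $\frac12(X_n+X_{-n})\ge\rho$ for every $n$. Now fix an integer $j\ne0$, take $\ell>2|j|$, and choose $t=2\pi j$. For this twist $X_{-j}=1$, and so

$$
\tfrac12(X_j+X_{-j})\ge\tfrac12(1+\rho^2)=\rho+\tfrac12(1-\rho)^2 .
$$

Summing over $n$, we obtain

$$
e^{-f_{2\ell}(2t)}\ge\rho^2+\mu_j\,\rho(1-\rho)^2 .
$$

By Eq. (17), both the left-hand side and $\rho^2$ tend to $e^{-2\kappa t^2}$, while $\rho\to e^{-\kappa t^2}\in(0,1)$. Thus $\mu_j\to0$. By Eq. (12), $\sum_nw_n$ is bounded and $w_j$ is bounded away from zero. It follows that $z_\ell(a^*)\to0$ for $a^*=(0,2\pi j,0,0)$.

Finally, let $a$ have the same vorticity as $a^*$. Equation (6) and $z_\ell\le1$ give $z_\ell(a)^2z_\ell(a^*-a)^2\le z_\ell(a^*)$. The factor $z_\ell(a^*-a)$ is bounded below by Eq. (9). This proves Eq. (18).

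### Step 3. Energy and entropy of a vortex

Let $a^\circ=\frac\pi2(1,-1,-1,1)$ be the boundary condition that winds once at a uniform rate. The number $y_\ell=z_\ell(a^\circ)\in(0,1]$ plays the role of the vortex fugacity at scale $\ell$. We compare $y_{b\ell}$ with $y_\ell$ for $b\ge4$.

Measure lengths in units of $\ell$, so that the large cell is $[0,b]^2$. Choose a small cell $B_0$ whose center $x_0$ lies in $[b/4,3b/4]^2$. There are at least $b^2/16$ choices.

On the outer boundary, the uniformly winding angle minus $\arg(x-x_0)$ is a single-valued function $\chi$, with derivative at most $C/b$ in absolute value. We normalize it to vanish at one boundary point, so that $|\chi|\le C$. Set $\chi=0$ on $B_0$, which is at distance at least $b/8$ from the boundary. Then extend $\chi$ to the whole square with Lipschitz constant $C/b$.

Let $a^{B_0}$ be the configuration of increments of $\arg(x-x_0)+\chi(x)$. Its outer boundary values are those of $y_{b\ell}$. It equals $a^\circ$ on $B_0$, and every other cell has zero vorticity.

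Consider a cell whose center is at distance $d\ge1$ from $x_0$. Its data differ by $O(d^{-2}+b^{-1})$ from linear data with gradient of modulus $1/d$. By Eq. (9),

$$
Q_\ell(a^{B_0}_B)\le\kappa_\ell d^{-2}+C\,[d^{-3}+(bd)^{-1}].
$$

The sum over $B\ne B_0$ is at most $2\pi\kappa_\ell\ln b+C$. In the same way, $|a^{B_0}|^2\le2\pi\ln b+C$. Equations (9) and (12) now give the energy estimate

$$
\Omega(a^{B_0})\ge c\,y_\ell\,b^{-\pi(\kappa_\ell+\epsilon)} .\tag{19}
$$

The entropy comes from the choice of $B_0$. Apply Lemma 2 with $\Gamma'=\Gamma$, $\tau=1$, and $\bar a$ equal to any one of the $a^{B_0}$. This gives

$$
y_{b\ell}\ge\frac{\int_\Gamma\Omega(\bar a+a)\,da}{\int_\Gamma\Omega(a)\,da}.
$$

Let $\Gamma_0\subset\Gamma$ be the finite-index subgroup on which all vorticities vanish modulo $\ell$. For $\ell\ge2$, the cosets $a^{B_0}+\Gamma_0$ are disjoint subsets of $\bar a+\Gamma$. By Eq. (6) and the inequality of arithmetic and geometric means,

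$$
\tfrac12\big[\Omega(a^{B_0}+a)+\Omega(a^{B_0}-a)\big]\ge\Omega(a^{B_0})\,\Omega(a).
$$

We integrate over $a\in\Gamma_0$, sum over $B_0$, and use Eq. (19). The result is

$$
y_{b\ell}\ge c\,P_\ell\;b^{\,2-\pi(\kappa_\ell+\epsilon)}\,y_\ell,\qquad P_\ell=\frac{\int_{\Gamma_0}\Omega}{\int_\Gamma\Omega}.\tag{20}
$$

If $\kappa>0$, then $P_\ell\to1$ at fixed $b$ and $\epsilon$. To see this, represent $\Gamma$ by increments in $(-\pi\ell,\pi\ell]$. The real configurations vanishing on the outer boundary form a lattice of parallel affine spaces, labelled by the vorticities and independent of $\ell$. The Haar measure is proportional to Lebesgue measure on these spaces.

By Eq. (12), $\Omega$ is dominated on their union by a fixed integrable Gaussian. On every space with a nonzero vorticity, $\Omega\to0$ pointwise by Eq. (18). On the remaining space, which lies in $\Gamma_0$, we have $\Omega\ge e^{-C|a|^2}$. Dominated convergence gives $P_\ell\to1$.

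Suppose now that $0<\kappa<2/\pi$. Choose $\epsilon$ so that $\pi(\kappa+\epsilon)<2$. Then choose $b$ so that $c\,b^{2-\pi(\kappa+\epsilon)}>2$, with $c$ as in Eq. (20). For all large $\ell$ we obtain $y_{b\ell}\ge2y_\ell$, which is incompatible with $0<y_\ell\le1$. Hence

$$
\kappa=0\quad\text{or}\quad\kappa\ge2/\pi .\tag{21}
$$

### Step 4. The stiffness bounds the correlations

We next prove that for $q\neq0$,

$$
\liminf_{|r|\to\infty}\frac{-\ln G_p(r)}{\ln|r|}\ge\frac{q^2}{2\pi\kappa},\tag{22}
$$

where the right-hand side is infinite if $\kappa=0$. This is the McBryan–Spencer bound [5] with the renormalized stiffness in place of the bare coupling. For one layer and $q=1$ it appears in Ref. [10].

Fix $\nu>1$. Let ring $n$ consist of all spins above the sites with $\nu^n\le|i|<\nu^n+1$. No bond joins its inside to its outside. We use the rings $n_0\le n\le n_1$ and their translates by $r$. Here $n_0$ is large and fixed, and $n_1$ is the largest integer with $\nu^{n_1}\le|r|/3$.

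In a large free box, lock the spins of each ring to a common angle. By Lemma 1(b) this can only increase $G_p$. By rotation invariance, the differences $t_n$ between consecutive rings are then independent of each other. They are also independent of the difference between the two outermost rings, and of the angles inside each innermost ring measured relative to it. Therefore

$$
G_p(r)\le\prod_{n_0\le n<n_1}\langle\cos qt_n\rangle^2 .
$$

The density of $t_n$ is proportional to $e^{-F_n(t)}$, where $F_n$ is $-\ln z$ for the twisted annulus. Thus $F_n''\le V_n:=F_n''(0)$. Integration by parts gives $q\langle\cos qt\rangle=\langle F_n'\sin qt\rangle$ and $\langle F_n'^2\rangle=\langle F_n''\rangle\le V_n$. Using Cauchy–Schwarz and $\langle\sin^2qt\rangle\le1-\langle\cos qt\rangle^2$, we find

$$
\langle\cos qt_n\rangle^2\le\frac{V_n}{V_n+q^2}.
$$

To estimate $V_n$, take a smooth $\psi$ equal to $1$ near $\{|x|\le1\}$ and to $0$ near $\{|x|\ge\nu\}$. Freeze a grid of fixed mesh $\ell$, interpolating the values $t\psi(i/\nu^n)$ at its vertices. For large $n$, cells meeting a ring have constant data and contribute a factor $1$.

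Lemma 1(b) bounds $V_n$ by the sum of $Q_\ell$ over the other cells. By Eq. (9), this sum tends to $\kappa_\ell\int|\nabla\psi|^2$ as $n\to\infty$. The infimum of the integral over $\psi$ is $2\pi/\ln\nu$. Letting $\ell\to\infty$, we get $\limsup_nV_n\le2\pi\kappa/\ln\nu$.

The left-hand side of Eq. (22) is therefore at least

$$
\frac1{\ln\nu}\ln\Big(1+\frac{q^2\ln\nu}{2\pi\kappa}\Big).
$$

Letting $\nu\to1$ proves Eq. (22).

### Step 5. All charged correlations decay together

For a finitely supported integer vector $k$ of zero charge, put $D(k)=-\ln\langle\cos k\cdot\theta\rangle$. This is finite, because on a connected lattice there is a current with sources $k$. By Lemma 1(c),

$$
D(k+k')+D(k-k')\le2D(k)+2D(k').\tag{23}
$$

Thus $n\mapsto D(k+nk')-n^2D(k')$ is concave on the integers. Taking $k=0$ gives $D(qk')\le q^2D(k')$. For general $k$, comparing the values at $-n$, $0$ and $1$ and using $D\ge0$ gives

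$$
D(k+k')\le(1+1/n)\,D(k)+(n+1)\,D(k')\qquad(n\ge1).\tag{24}
$$

For $q\ne0$, let $G^{(q)}(r)=\langle\cos q(\theta_{0,1}-\theta_{r,1})\rangle$. We have just shown that $G^{(q)}\ge G^{q^2}$.

For an upper bound, rotation invariance gives $G^{(q)}=2\langle\sin q\theta_{0,1}\sin q\theta_{r,1}\rangle$. Take the angles in $(-\pi,\pi]$ and condition on their absolute values. Their signs then form a ferromagnetic Ising model, whose correlations are nonnegative. Since $|\sin q\theta|\le|q||\sin\theta|$, it follows that $G^{(q)}\le q^2G$.

The vectors $k$ defining $G_p$ and $G^{(q)}$ differ by a fixed vector $p'$ of zero charge minus its translate. By Eq. (23), this difference has $D\le4D(p')$, uniformly in $r$. Also $G^{(q)}\to0$ by Eq. (22). Applying Eq. (24) in both directions, with $n$ arbitrarily large, yields $\ln G_p/\ln G^{(q)}\to1$. This proves Eq. (16).

The same argument shows that

$$
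G_{mm'}(r):=\langle\cos(\theta_{0,m}-\theta_{r,m'})\rangle=G(r)^{1+o(1)}.
$$

For $q=0$, Eq. (23) gives $G_p\ge e^{-4D(p)}$. Part (iii) is proved.

### Step 6. The critical temperature

We use two classical inequalities for ferromagnetic XY models with pair interactions.

The first is the Simon–Lieb–Rivasseau inequality [20]. If a set of spins $S$ separates $x$ from $y$, then in zero field

$$
\langle\cos(\theta_x-\theta_y)\rangle\le\sum_{u\in S}\langle\cos(\theta_x-\theta_u)\rangle\langle\cos(\theta_u-\theta_y)\rangle .
$$

By iteration, all $G_{mm'}$ decay exponentially as soon as, for some $L\ge1$,

$$
\max_m\sum_{m'}\sum_{|r|_\infty=L}G_{mm'}(r)<1 .\tag{25}
$$

If $\kappa=0$, Eq. (22) and Step 5 imply Eq. (25) for large $L$. So $\kappa=0$ implies exponential decay.

The second inequality [21] states that, with nonnegative fields coupled to the $\cos\theta_u$, the covariance of $\sin\theta_x\sin\theta_y$ and $\cos\theta_u$ is nonpositive. A boundary clamped at zero acts on the interior as such a field. Removing the field and then enlarging the box shows that

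$$
\langle\sin\theta_x\sin\theta_y\rangle_{\rm cell}\le\tfrac12\langle\cos(\theta_x-\theta_y)\rangle .
$$

Let $v,v'$ run over the boundary spins of a cell, excluding the corners. Write $\tilde v$ for the interior neighbor of $v$, $J_v$ for their coupling, and $v_1$ for the horizontal coordinate of $v$. The Hessian of the interior free energy $-\ln Z$ in the boundary angles has off-diagonal entries $-\beta^2J_vJ_{v'}\langle\sin\theta_{\tilde v}\sin\theta_{\tilde v'}\rangle_{\rm cell}$. Its rows sum to zero by rotation invariance. Adding the contribution of the bonds along the boundary, we get

$$
\kappa_\ell=\frac{\beta\mathcal J}{\ell}+\frac{\beta^2}{2\ell^2}\sum_{v,v'}J_vJ_{v'}(v_1-v_1')^2\langle\sin\theta_{\tilde v}\sin\theta_{\tilde v'}\rangle_{\rm cell}.
$$

If the correlations decay exponentially, the sum is at most $C\ell$, and so $\kappa=0$. Exponential decay is therefore equivalent to $\kappa=0$.

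If $\kappa>0$, then Eq. (25) fails for every $L$. Hence $G_{mm'}(r)\ge1/(8ML)$ for some $m,m'$ and some $r$ with $|r|_\infty=L$. By symmetry we may take $r_1=L$. Reflecting in the line $i_1=L$ and using Eq. (23), we obtain

$$
G_{mm}(2L\hat{\mathbf x})\ge(8ML)^{-4},
$$

and likewise along $\hat{\mathbf y}$. Any two spins can be joined by at most two such steps and a bounded number of single bonds. A bounded number of further applications of Eq. (23) gives $-\ln G(r)\le C\ln(2+|r|)$. Together with Eqs. (16) and (22), this proves Eq. (15) whenever $\kappa>0$.

Each $\kappa_\ell$ is analytic in $\beta$, and it is nondecreasing by Lemma 1(b). By Eqs. (10) and (21),

$$
\{\beta:\kappa>0\}=\bigcap_\ell\{\beta:\kappa_\ell\ge2/\pi\}.
$$

This set is nonempty. Indeed, $G$ dominates the correlation of an isolated layer, which obeys a power-law lower bound at low temperature [6]. The set is therefore a closed half-line $[\beta_c,\infty)$, and $\kappa\le\beta\mathcal J$ gives $\beta_c\ge2/(\pi\mathcal J)$. Parts (i) and (ii) follow with $T_c=1/\beta_c$.

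Finally, $\kappa_\ell$ vanishes at $\beta=0$ and is at least $2/\pi$ at $\beta_c$. Being analytic and nondecreasing, it is strictly increasing. It thus crosses $2/\pi$ exactly once, at a temperature $T_\ell^*\ge T_c$. Equation (10) gives $T^*_{b\ell}\le T_\ell^*$. Since $\kappa_\ell\to0$ for every $T>T_c$, we have $T_\ell^*\to T_c$. This completes the proof of the Theorem. ∎

### Consequences for the bilayer

For $M=2$ and any $K>0$, Eq. (16) places the pair correlation between $G^{4+o(1)}$ and $G^{1-o(1)}$. It cannot decay algebraically while $G$ decays exponentially, so there is no BKT-paired phase. The lower bound is one half of the relation $\eta_{\rm pair}=4\eta$ observed in Ref. [13].

We can also locate the two temperatures of Ref. [12]. The upper one, $T_{P\text{-}BKT}$, is the large-$L$ limit of the temperature at which $\Upsilon^\parallel_{\rm tot}(L)$ crosses $2T/\pi$. By Eq. (10), this crossing lies at or below $T_L^*$. Hence $T_{P\text{-}BKT}\le T_c$. The whole window identified there as paired lies in the phase where in-layer correlations are algebraic.

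The lower one, $T_{NK}$, is the crossing of $\Upsilon_{\rm slab}=T\langle\mathcal W_1^2\rangle$ with the same line. This modulus is the response to shifts $\Delta/L$ on the $x$-bonds of the first layer only. For even $L$, delete all bonds except those of $L^2/2$ disjoint plaquettes, each made of two $x$-bonds and two inter-layer bonds. By Lemma 1(b) the response can only decrease, so

$$
\Upsilon_{\rm slab}\ge\frac T2\,\frac{\sum_nn^2I_n(\beta J)^2I_n(\beta K)^2}{\sum_nI_n(\beta J)^2I_n(\beta K)^2}>0.\tag{26}
$$

This bound is uniform in $L$ and holds at every temperature. Thus $\Upsilon_{\rm slab}$ stays positive even in the disordered phase, and it is not an order parameter. Small loops running through both layers contribute to $\mathcal W_1$ and cancel in $\mathcal W_1+\mathcal W_2$.

## V. Conclusions

We have proved that the total helicity modulus of any finite ferromagnetic stack of XY layers jumps from zero to at least $2T/\pi$. The jump occurs at the temperature where every charged correlation function becomes algebraic. The constant depends neither on the number of layers nor on the couplings. Per layer it is $2T/(\pi M)$, the value indicated for $M=2$ by the simulations of Refs. [12,14]. With clamped boundaries, the crossing method gives an upper bound on $T_c$ at every size, and this bound converges to $T_c$ without any assumed scaling form.

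Two questions remain open for $M\ge2$. The first is the equality $\Upsilon(T_c)=2T_c/\pi$. By Ref. [10] it holds for $M=1$, so the constant in Eq. (14) cannot be improved in general. For coupled layers we have proved only the inequality, and the exponent in Eq. (15) only as a bound. The second concerns the torus. There we have bounded the winding-number estimator from above by $\Upsilon_L$, but have not determined its limit for $T\le T_c$, which is expected to differ slightly from $\Upsilon$ [22].
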